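\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\d}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\BE}{{\sf BE}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\lip}{\mathrm{lip}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dive}{\mathrm{div}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
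\newcommand{\G}{{\sf G}}
\newcommand{\eps}{\varepsilon}

\title{Tensor-Valued Distributional Ricci Bounds, Gromov Precompactness,
and the Structure of Limit Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop comparison geometry for spaces whose Ricci tensor is bounded from
below only in the negative Sobolev space $W^{-1,\infty}$. The lower bound may be
a tensor, so the condition survives every Lipschitz change of the metric. We prove
\begin{itemize}
\item volume doubling, the Poincar\'e inequality and Gaussian heat kernel bounds,
\item compactness of the corresponding class $\BE(K,N,A)$ of metric measure
spaces, and rectifiability of its members,
\item for limits of Riemannian manifolds, constancy of the dimension and, in the
noncollapsed case, volume convergence, the cone structure of tangents, and
differentiable stability.
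\end{itemize}
The results apply to Hermitian manifolds with bounded torsion and Chern--Ricci
curvature bounded from below, and to closed $G_2$-structures with scalar
curvature bounded from below.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background.}
Gromov's precompactness theorem and the work of Cheeger and Colding \cite{Co,CC}
describe manifolds with $\Ric\ge K$ and their limits. The theory of $\RCD$ spaces
does the same synthetically \cite{EKS,GMS,MN,BS}. Sturm \cite{St} proposed to
replace the constant $K$ by a distribution $\kappa\in W^{-1,\infty}$. He proved
that the resulting Bochner inequality is equivalent to a gradient estimate, and
that such bounds arise from Lipschitz time changes and from semi-convex
boundaries. The analytic theory was extended in \cite{ERST}.

Compactness or structure theorems are known when the negative part of the bound is
small in $L^p$ \cite{PW} or in a Kato class \cite{CMT1,CMT2}, most recently for
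measure-valued bounds on metric measure spaces \cite{BRRT}. They are also known
for the Bakry--\'Emery tensor of a bounded vector field \cite{WZ,ZZ}.

Apart from the drift term in the last case, all these bounds are scalar. This is
a serious restriction. If $\Ric-\kappa g\ge0$, then the trace-free part of $\Ric$
is a measure, whereas for a general Lipschitz metric it is only a distribution.
The special form of the bounds is also what makes the usual tools work, namely
Laplace comparison, the Feynman--Kac formula, and time change.

\paragraph{Objective.}
We extend the compactness and structure theory to lower bounds which are
\emph{tensor-valued} distributions. On a Riemannian manifold, the model
assumption is
\begin{equation}\label{model}
\Ric+\dive\,T\ge Kg,\qquad |T|\le A,
\end{equation}
where $(\dive\,T)_{jk}=\nabla_iT^i_{jk}$ and nothing is assumed about the
derivatives of $T$. The scalar bounds of \cite{St} correspond to
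$T^i_{jk}=b^ig_{jk}$. On a metric measure space, \eqref{model} becomes the
Bochner inequality $\BE(K,N,A)$ of Definition \ref{def-be}. For such spaces we
prove
\begin{itemize}
\item doubling, Poincar\'e and two-sided Gaussian estimates, with constants that
depend only on $K,N,A$ (Theorems \ref{doubling} and \ref{kernel});
\item that the class is compact for pointed measured Gromov--Hausdorff
convergence (Theorem \ref{compact});
\item that all tangents are $\RCD(0,N)$ spaces and that the space is rectifiable
(Theorem \ref{rect}).
\end{itemize}
For sequences of closed $n$-manifolds satisfying \eqref{model} we prove in
addition that
\begin{itemize}
\item every limit has constant dimension (Theorem \ref{constdim});
\item without collapse, the volume measures converge to $\HH^n$ and all tangents
of the limit are metric cones; if the limit is a smooth closed $n$-manifold, then
the manifolds are eventually diffeomorphic to it (Theorem \ref{noncoll}).
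\end{itemize}
Bounds of the form \eqref{model} occur naturally when a geometric structure has
bounded torsion, since the Ricci tensor then contains a derivative of the
torsion. This gives the applications in Corollary \ref{torsion}.

Three limitations should be stated. We give no optimal transport formulation of
$\BE(K,N,A)$. Constancy of the dimension is proved only for limits of manifolds.
And we do not claim that our class contains the $L^p$ or Kato classes.

\paragraph{Outline.}
{\bf Section 2} contains the definitions and examples.

{\bf Section 3} contains the basic estimate: the Fisher information of the heat
flow is at most $C/t$. The point is that the Bochner inequality, applied to a
small power of the solution, produces a quartic term which absorbs the error
caused by $T$. No information on volumes is needed. By duality we obtain
Lipschitz bounds. The use of entropy production goes back to Nash \cite{Na} and,
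for $\Ric\ge0$, to Ni \cite{Ni}. Related quartic terms appear in \cite{GST}.

In {\bf Section 4} we prove Hamilton's gradient estimate \cite{Ha} up to an
additive error. This is enough for volume doubling. We then pass from gradient
bounds to heat kernel bounds, in the spirit of \cite{CS}.

{\bf Section 5} proves compactness, along the general lines of
\cite{GMS,AH,CMT1}, and {\bf Section 6} proves rectifiability.

{\bf Section 7} treats limits of manifolds. The proof of constancy of the
dimension applies a commutator identity of the kind used in \cite{AT,BS} to the
diagonal of the heat kernel; compare also \cite{BGHZ}. Volume convergence is
derived from the Cram\'er--Rao inequality.

\paragraph{Basic concepts and notations.}
An \emph{mm-space} $(X,\d,\mm)$ is a complete separable length space with a Borel
measure of full support which is finite on bounded sets. We always assume that
the Cheeger energy $\E(f)=\int|\nabla f|^2d\mm$ is quadratic, and that the
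Sobolev-to-Lipschitz property holds: every $f\in W^{1,2}$ with $|\nabla f|\le1$
has a $1$-Lipschitz version. Truncation with cone functions gives the local form
of this property: if $f$ is Lipschitz and $|\nabla f|\le g$ a.e.\ with $g$
continuous, then the slope satisfies $\lip f\le g$ everywhere.

We write $\Gamma(f,g)=\nabla f\cdot\nabla g$, $\Gamma(f)=|\nabla f|^2$,
$P_t=e^{t\Delta}$ and $V(x,r)=\mm(B_r(x))$. The spaces of bounded and of
boundedly supported Lipschitz functions are $\Lip_b$ and $\Lip_{bs}$. Integrals
are taken with respect to $\mm$ unless indicated otherwise. Positive constants
$C,c,t_0,r_0$ depend only on $(K,N,A)$, uniformly on bounded parameter sets. The
constants $t_0,r_0\le1$ will be decreased finitely many times.

\section{Tensor-Valued $W^{-1,\infty}$ Ricci Bounds}

In this section we formulate the curvature condition, first for mm-spaces and
then for manifolds.

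\subsection{The Bochner Inequality $\BE(K,N,A)$}

Put $\T=\mathrm{Dom}(\Delta)\cap L^\infty$. We call an mm-space \emph{regular} if
for some constant $C_*$
\begin{equation}\label{reg}
\|\nabla f\|_4^2\le C_*\|f\|_\infty\big(\|\Delta f\|_2+\|\nabla f\|_2\big)
\qquad(\forall f\in\T).
\end{equation}
The value of $C_*$ will not enter our estimates. On a regular space, $\T+\R$ is
closed under products and under composition with smooth functions. For $f\in\T$
and $\varphi\in\T+\R$ we put
$$\Gamma_2(f;\varphi)=\int\Big[\tfrac12\Gamma(f)\Delta\varphi
+\Delta f\,\Gamma(f,\varphi)+\varphi(\Delta f)^2\Big].$$
If $\Delta f\in W^{1,2}$, this equals
$\int[\frac12\Gamma(f)\Delta\varphi-\varphi\,\Gamma(f,\Delta f)]$.

\begin{Def}\label{def-be}
Let $K\in\R$, $N\in[1,\infty)$ and $A\ge0$. An mm-space satisfies $\BE(K,N,A)$ if
it is regular and if, for all $f\in\T$ and all nonnegative $\varphi\in\T+\R$,
\begin{equation}\label{be}
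\Gamma_2(f;\varphi)\ge\int\varphi\Big[K\,\Gamma(f)+\frac1N(\Delta f)^2\Big]
-A\int\Gamma(f)\,|\nabla\varphi|.
\end{equation}
\end{Def}

\begin{remark}\label{rem}
{\bf i)} By \eqref{reg}, both sides of \eqref{be} are continuous under
convergence of $f$ and $\varphi$ in the graph norm of $\Delta$ with bounded
supremum norms.

{\bf ii)} The rescaled space $(X,\d/r,c\,\mm)$ satisfies $\BE(r^2K,N,rA)$.

{\bf iii)} For $A=0$, \eqref{be} is the usual Bochner inequality. Hence
$\BE(0,N,0)$ implies $\RCD(0,N)$ by \cite{EKS}. The volume growth bound required
there follows from Theorem \ref{doubling}.
\end{remark}

\begin{ex}
Let $\kappa\in W^{-1,\infty}(X)$ in the sense of \cite{St} have norm at most $A$.
Suppose that $X$ is regular and that
$\Gamma_2(f;\varphi)-\langle\varphi\Gamma(f),\kappa\rangle$ dominates both
$\int\varphi\,\Gamma(|\nabla f|)$ and $\frac1N\int\varphi(\Delta f)^2$. These are
the $L^1$- and $L^2$-Bochner inequalities with bound $\kappa$. Since
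$$|\langle\varphi\Gamma(f),\kappa\rangle|\le
A\int\Gamma(f)|\nabla\varphi|
+\int\varphi\Big[(A+2A^2)\Gamma(f)+\tfrac12\Gamma(|\nabla f|)\Big],$$
their average gives $\BE(-A-2A^2,2N,A)$.
\end{ex}

\subsection{Riemannian Manifolds}

\begin{Def}
$\M(n,K,A)$ is the class of closed connected Riemannian $n$-manifolds such that
\begin{equation}\label{dual}
\int\langle\Ric-Kg,S\rangle\,d\vol\ge-A\int|\nabla S|\,d\vol
\end{equation}
for every smooth symmetric contravariant $2$-tensor $S\ge0$.
\end{Def}

Tensor norms are Hilbert--Schmidt norms. Integration by parts shows that
\eqref{model} implies \eqref{dual}.

\begin{Prop}\label{mfd}
Let $M\in\M(n,K,A)$ and $\eps\in(0,1)$. Then for $f\in\T$ and $0\le\varphi\in\T$
\begin{equation}\label{hess}
\Gamma_2(f;\varphi)\ge\int\varphi\Big[(1-\eps)|\Hess f|^2
+\Big(K-\frac{A^2}\eps\Big)\Gamma(f)\Big]-A\int\Gamma(f)|\nabla\varphi|.
\end{equation}
In particular, $M$ satisfies $\BE(K-A^2/\eps,\,n/(1-\eps),\,A)$.
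\end{Prop}

\begin{proof}
Regularity follows from elliptic regularity and the Gagliardo--Nirenberg
inequality. For smooth $f,\varphi$, apply Bochner's formula and \eqref{dual} with
$S=\varphi\,\nabla f\otimes\nabla f$, and use
$$A|\nabla S|\le A\,\Gamma(f)|\nabla\varphi|
+\varphi\big[\eps|\Hess f|^2+\eps^{-1}A^2\Gamma(f)\big].$$
The general case follows by approximation.
\end{proof}

We write $*$ for any linear combination of contractions with universal
coefficients.

\begin{lma}\label{criterion}
Assume that $\Ric=R+E*\nabla D+Q$ with $R\ge-\Lambda g$ and
$|D|,|E|,|\nabla E|,|Q|\le\Lambda$. Then $M\in\M(n,-\Lambda',\Lambda')$ with
$\Lambda'=\Lambda'(n,\Lambda)$.
\end{lma}

\begin{proof}
Pair with $S\ge0$, integrate by parts, and use $|S|\le\tr S$.
\end{proof}

\begin{ex}
Let $(M,g)\in\M(n,K,A)$, and let $g'$ be a metric with
$\Lambda^{-1}g\le g'\le\Lambda g$ and $|\nabla g'|\le\Lambda$. The difference $D$
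of the Levi-Civita connections is bounded, and $\Ric'-\Ric$ consists of traces of
$\nabla D$ and of $D\otimes D$. Applying \eqref{dual} to
$S\cdot d\vol'/d\vol$ and integrating by parts, we get $(M,g')\in\M(n,K',A')$
with $K',A'$ depending only on $n,K,A,\Lambda$. By mollification and Theorem
\ref{compact}, every Lipschitz metric on a closed manifold therefore satisfies
some condition $\BE(K,N,A)$.
\end{ex}

\begin{ex}
On $(\R/2\pi\mathbb Z)^3$ consider $g_j=dx^2+e^{2a}dy^2+e^{-2a}dz^2$ with
$a=j^{-1}\sin jx$. By the previous example, all $g_j$ lie in one class
$\M(3,K,A)$. The Ricci eigenvalues are $-2a'^2$ and $\pm a''$. Thus every scalar
lower Ricci bound for $g_j$ has mean value at most $-2j/\pi$. No uniform $L^p$,
Kato or scalar $W^{-1,\infty}$ bound holds along this sequence.
\end{ex}

\section{Fisher Information and Gradient Estimates}

Throughout Sections 3 and 4, $(X,\d,\mm)$ satisfies $\BE(K,N,A)$. Note that for
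$f\in L^2\cap L^\infty$, the map $t\mapsto\nabla P_tf$ is continuous on
$(0,\infty)$ with values in $L^4$, by \eqref{reg}. This justifies the
differentiations below.

\subsection{Fisher Information}

\begin{lma}\label{identity}
Let $0\le f\in L^2\cap L^\infty$ and $\eps>0$. Put $U=P_sf+\eps$,
$l=\log(U/\eps)$, $a=\Delta l$ and $g=\Gamma(l)$. Let $\varphi=1$, or
$\varphi=P_{t-s}\psi$ with $\psi\in L^2\cap L^\infty$. Then for $0<s<t$
$$-\frac d{ds}\int Ug\,\varphi=2\,\Gamma_2(l;U\varphi)
=\int U\Big[g\Delta\varphi+2(a+g)\Gamma(l,\varphi)+\varphi(2a^2+3ag+g^2)\Big].$$
\end{lma}

\begin{proof}
We have $\Delta U=U(a+g)$. The second equality follows by expanding
$\Delta(U\varphi)$ and $\Gamma(l,U\varphi)$. For the first one, use
$\partial_s(Ug)=2\Gamma(l,\Delta U)-g\Delta U$ and
$\int\varphi\,\Gamma(l,\Delta U)=-\int\Delta U\,[\varphi a+\Gamma(l,\varphi)]$.
\end{proof}

\begin{thm}\label{fisher}
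Let $0\le\psi\in L^1\cap L^\infty$ with $\int\psi=1$, and let
$0<\theta\le\frac1{18N}$. Put $\alpha=2(\frac1N-9\theta)$ and
$\beta=2(A^2/\theta+|K|)$. Then for all $t>0$
$$I(t):=\int\frac{\Gamma(P_t\psi)}{P_t\psi}\le\frac{1+\beta t}{\alpha t}.$$
\end{thm}

\begin{proof}
Use the notation of Lemma \ref{identity} with $f=\psi$, and put $I_\eps=\int Ug$.
Then
$$-\tfrac12I_\eps'=\Gamma_2(l;U)=\int U\big(a^2+\tfrac32ag+\tfrac12g^2\big).$$
We apply \eqref{be} to $v=(U^\theta-\eps^\theta)/\theta$ and
$\varphi=U^{1-2\theta}$. Here
$$\Delta v=U^\theta(a+\theta g),\qquad
\Delta\varphi=(1-2\theta)\,\varphi\,\big(a+(1-2\theta)g\big),$$
and therefore
$$\Gamma_2(v;\varphi)=\int U\Big[a^2+(\tfrac32-\theta)ag
+(\tfrac12-\theta+\theta^2)g^2\Big].$$
Subtracting and using \eqref{be}, we obtain
\begin{align*}
\Gamma_2(l;U)&=\Gamma_2(v;\varphi)+\int U\big[\theta ag+\theta(1-\theta)g^2\big]\\
&\ge\int U\Big[\frac{a^2}N-3\theta|a|g+\frac\theta2g^2-Ag^{3/2}+Kg\Big].
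\end{align*}
Now $3\theta|a|g\le\frac\theta4g^2+9\theta a^2$ and
$Ag^{3/2}\le\frac\theta4g^2+\frac{A^2}\theta g$. Hence
$I_\eps'\le-\alpha\int Ua^2+\beta I_\eps$.

Moreover, $I_\eps=-\int a\,P_t\psi$, so $I_\eps^2\le\int Ua^2$ by the
Cauchy--Schwarz inequality. Thus $I_\eps'\le-\alpha I_\eps^2+\beta I_\eps$. This
implies $I_\eps(t)\le(1+\beta t)/(\alpha t)$. Finally let $\eps\to0$.
\end{proof}

\begin{cor}
The heat flow preserves mass. For $t\le1$, $\psi\in L^1\cap L^2$ and
$h\in\Lip_b$,
\begin{align}
\|\nabla P_t\psi\|_1&\le Ct^{-1/2}\|\psi\|_1,\label{L1}\\
\|P_th-h\|_\infty&\le C\sqrt t\,\Lip\,h.\label{moment}
\end{align}
\end{cor}

\begin{proof}
Estimate \eqref{L1} follows from the Cauchy--Schwarz inequality and truncation.
For $h\in\Lip_{bs}$ it gives
$$\Big|\int h\,(P_t\psi-\psi)\Big|\le\int_0^t\!\!\int|\nabla h||\nabla P_s\psi|\,ds
\le C\sqrt t\,\Lip\,h\,\|\psi\|_1.$$
Cut-off functions $h\uparrow1$ with $\Lip\,h\to0$ yield conservation of mass.
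Multiplying a general $h\in\Lip_b$ by such cut-off functions yields
\eqref{moment}.
\end{proof}

\subsection{Gradient Estimates}

\begin{thm}\label{grad}
For $t\le t_0$ the following hold.

{\bf i)} If $f\in W^{1,2}\cap L^\infty$ and $L:=\|\nabla f\|_\infty<\infty$, then
$$\Gamma(P_tf)\le P_t\Gamma(f)+C\sqrt t\,L^2\le2L^2.$$

{\bf ii)} If $f\in L^\infty$, then $\Lip(P_tf)\le Ct^{-1/2}\|f\|_\infty$.
\end{thm}

\begin{proof}
{\bf i)} Put $u_t=P_tf$ and $S_s\psi=2|K|P_s\psi+2A|\nabla P_s\psi|$. For
$0\le\psi\in L^2\cap L^\infty$ we have
$\frac d{ds}\int\Gamma(u_{t-s})P_s\psi=2\Gamma_2(u_{t-s};P_s\psi)$. Hence by
\eqref{be}
\begin{equation}\label{duhamel}
\int\Gamma(u_t)\psi\le\int\Gamma(f)P_t\psi
+\int_0^t\!\!\int\Gamma(u_{t-s})\,S_s\psi\,ds.
\end{equation}
By \eqref{L1} and spectral calculus, $\|S_s\psi\|_p\le Cs^{-1/2}\|\psi\|_p$ for
$p=1,2$. By \eqref{reg}, $\|\Gamma(u_t)\|_2=O(t^{-1/2})$. So \eqref{duhamel}
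extends to all nonnegative $\psi\in L^2$.

For $\lambda>0$, let $M_\lambda(t)$ be the supremum of $\int\Gamma(u_t)\psi$ over
all $\psi\ge0$ with $\|\psi\|_1\le1$ and $\|\psi\|_2\le\lambda$. Then
$M_\lambda(t)=O(t^{-1/2})$, and \eqref{duhamel} gives
$$M_\lambda(t)\le L^2+C\int_0^ts^{-1/2}M_\lambda(t-s)\,ds.$$
This shows first that $M_\lambda$ is bounded on $(0,1]$, and then that
$M_\lambda\le2L^2$ on $(0,t_0]$, with $t_0$ independent of $\lambda$. Thus
$\Gamma(u_t)\le2L^2$. Inserting this in \eqref{duhamel} proves the claim.

{\bf ii)} By approximation we may assume $f\in\Lip_{bs}$. Then
$G:=\sup_{t\le t_0}t\|\nabla u_t\|_\infty^2$ is finite. For $s\in[t/2,t]$, part
i) gives $\Gamma(u_t)\le P_{t-s}\Gamma(u_s)+CG/\sqrt t$. Integrate in $s$ and use
$2\int_0^tP_{t-s}\Gamma(u_s)\,ds=P_t(f^2)-u_t^2$. This yields
$G\le\|f\|_\infty^2+C\sqrt{t_0}\,G$, which proves the claim for small $t_0$.
\end{proof}

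Note that the proof of i) does not use the Sobolev-to-Lipschitz property. From
now on, $P_tf$ denotes the continuous version.

\section{Volume Doubling and Heat Kernel Bounds}

We now turn the estimates of the previous section into geometric information.

\begin{lma}\label{tail}
For $t\le t_0$, $r>0$ and $x\in X$, we have
$P_t1_{X\setminus B_r(x)}(x)\le Ce^{-r^2/10t}$.
\end{lma}

\begin{proof}
Put $h=-L\,(r-\d(x,\cdot))_+$ with $L>0$. For $0\le\psi\in L^1\cap L^\infty$, the
derivative of $s\mapsto\int e^{P_{t-s}h}P_s\psi$ is
$\int e^{P_{t-s}h}\,\Gamma(P_{t-s}h)P_s\psi$. Thus Theorem \ref{grad} gives
$P_te^h\le\exp(P_th+2L^2t)$. Since $e^h=1$ outside $B_r(x)$, \eqref{moment}
bounds the quantity in question by $\exp(-Lr+CL\sqrt t+2L^2t)$. Choose
$L=r/4t$.
\end{proof}

\begin{thm}\label{doubling}
$V(x,2r)\le C\,V(x,r)$ for all $x\in X$ and $r\le r_0$.
\end{thm}

\begin{proof}
{\bf i)} Put $f=(1-\d(x,\cdot)/r)_+$ and $t=\delta r^2$. By \eqref{moment}, we
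can fix $\delta=\delta(K,N,A)\le1$ such that $P_tf(x)\ge\frac12$. Let
$\eps\in(0,1)$, to be chosen below. Let $0\le\psi\in L^1\cap L^\infty$ with
$\int\psi=1$, and put $U_s=P_sf+\eps$ and
$$E(s)=\int\frac{\Gamma(U_s)}{U_s}\,P_{t-s}\psi.$$
By Theorem \ref{grad}, $\Gamma(U_s)\le2/t$. Lemma \ref{identity}, \eqref{be} and
\eqref{L1} therefore give
$$E'(s)\le C\int\Gamma(\log U_s)\Big[U_sP_{t-s}\psi+|\nabla(U_sP_{t-s}\psi)|\Big]
\le\frac{C}{\eps^2\,t\,\sqrt{t-s}}.$$
Hence $tE(t)\le\int_0^tE(s)\,ds+C\eps^{-2}\sqrt t$. On the other hand,
$$\int_0^tE(s)\,ds=\int\psi\big[P_t(U_0\log U_0)-U_t\log U_t\big]
\le\int\psi\,U_t\log\frac2{U_t}.$$
As $\psi$ is arbitrary,
\begin{equation}\label{hamilton}
t\,\Gamma(\log U_t)\le\log(2/U_t)+C\eps^{-3}\sqrt t.
\end{equation}

{\bf ii)} Suppose that the last term in \eqref{hamilton} is at most $1$. Then
$\sqrt{1+\log(2/U_t)}$ is Lipschitz with constant $1/(2\sqrt t)$. Since
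$U_t(x)\ge\frac12$, it follows that $U_t\ge c_1$ on $B_{2r}(x)$, where
$c_1\in(0,1)$ depends only on $\delta$ and \emph{not on} $\eps$.

We now choose $\eps=c_1/2$, and then $r_0$ so small that the supposition holds.
Then $P_tf\ge c_1/2$ on $B_{2r}(x)$, and so
$\frac{c_1}2V(x,2r)\le\int P_tf\le V(x,r)$.
\end{proof}

Since $X$ is a complete length space, it follows that $X$ is proper and that
\begin{equation}\label{distort}
V(x,r)\le Ce^{C\d(x,y)/r}\,V(y,r)\qquad(r\le r_0).
\end{equation}

\begin{thm}\label{kernel}
The heat flow has a continuous kernel, and for $t\le t_0$
\begin{gather*}
\frac{c}{V(x,\sqrt t)}\,e^{-C\d(x,y)^2/t}\le p_t(x,y)
\le\frac{C}{V(x,\sqrt t)}\,e^{-c\,\d(x,y)^2/t},\\
\Lip\,p_t(x,\cdot)\le\frac C{\sqrt t\,V(x,\sqrt t)}.
\end{gather*}
On every ball $B$ of radius $r\le r_0$, the Poincar\'e inequality
$\int_B|f-f_B|^2\le Cr^2\int_B\Gamma(f)$ holds, where $f_B$ is the mean value.
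\end{thm}

\begin{proof}
{\bf i)} Fix $y\in X$ and $\delta>0$. Put $u_t=P_t1_{B_\delta(y)}/V(y,\delta)$
and $m(t)=V(y,\sqrt t)\sup u_t$. Clearly $m(t)\le1$ for $t\le\delta^2$.

Let $\delta^2<t\le t_0$, $x\in X$ and $\eta\in(0,1)$. By Theorem \ref{grad} ii),
$$u_t(x)\le\frac1{V(x,\eta\sqrt t)}\int_{B_{\eta\sqrt t}(x)}u_t
+C\eta\,\sup u_{t/2}.$$
By symmetry of $P_t$ and Lemma \ref{tail}, the integral is at most
$Ce^{-\d(x,y)^2/40t}$. With doubling and \eqref{distort}, we obtain
$m(t)\le C_\eta+C\eta\,m(t/2)$. Fix $\eta$ with $C\eta\le\frac12$ and iterate.
This gives $m(t)\le C$, uniformly in $\delta$.

Letting $\delta\to0$ yields $|P_tf(y)|\le C\|f\|_1/V(y,\sqrt t)$ for
$f\in L^1\cap L^\infty$. So a kernel exists, and
$p_t(y,\cdot)\le C/V(y,\sqrt t)$. The Lipschitz bound follows from Theorem
\ref{grad} ii) and the semigroup property.

{\bf ii)} In $p_{2t}(x,y)=\int p_t(x,\cdot)p_t(\cdot,y)$, every point has
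distance at least $\d(x,y)/2$ from $x$ or from $y$. Thus Lemma \ref{tail}, part
i) and \eqref{distort} give the upper bound.

By Lemma \ref{tail}, half of the mass of $p_t(x,\cdot)$ lies in
$B_{C\sqrt t}(x)$. Hence $p_{2t}(x,x)=\int p_t(x,\cdot)^2\ge c/V(x,\sqrt t)$. The
Lipschitz bound extends this to $\d(x,y)\le c\sqrt t$, and chaining along a
geodesic gives the lower bound.

{\bf iii)} The form $\E$ is a strongly local regular Dirichlet form. By the
Sobolev-to-Lipschitz property, its intrinsic metric is $\d$. For such forms,
two-sided Gaussian bounds up to a given scale imply the Poincar\'e inequality up
to a comparable scale, with controlled constants \cite[Section 2]{HS}.
\end{proof}

\section{Compactness and Stability}

Pointed spaces will be normalized by $V(x,1)=1$. We realize pointed measured
Gromov--Hausdorff (pmGH) convergence $X_j\to X$ in a common proper metric space
$Z$. A uniformly bounded sequence $w_j\in L^1(\mm_j)$ converges \emph{strongly}
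to $w$ if for each $\eps>0$ there is $h\in C_c(Z)$ with
$\|w-h\|_{L^1(\mm)}<\eps$ and $\limsup_j\|w_j-h\|_{L^1(\mm_j)}<\eps$.

\begin{thm}\label{compact}
Let $(X_j,\d_j,\mm_j,x_j)$ be normalized spaces satisfying $\BE(K_j,N_j,A_j)$,
where $(K_j,N_j,A_j)\to(K,N,A)$. Then a subsequence converges in the pmGH sense,
and every limit is an mm-space satisfying $\BE(K,N,A)$. The heat kernels converge
locally uniformly.
\end{thm}

\begin{proof}
{\bf i)} \emph{The limit semigroup.} By Theorem \ref{doubling} and Gromov's
criterion, a subsequence converges to a proper length space $(X,\d,\mm)$ whose
measure has full support. By Theorem \ref{kernel} and \eqref{moment}, the heat
kernels are locally equicontinuous in space and time and have uniform Gaussian
tails. Along a further subsequence they converge to the kernel of a symmetric
conservative semigroup $P_t$ on $X$, which is strongly continuous by
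\eqref{moment}. Denote its Dirichlet form by $\E'$ and its generator by $\Delta$.

Let $\D$ be the linear span of the functions
$$f=\int\chi(t)\,P_th\,dt,\qquad h\in\Lip_{bs}(Z),\quad
\chi\in C_c^\infty(0,t_0).$$
Let $f_j$ denote the function on $X_j$ given by the same formula. Replacing
$\chi$ by $-\chi'$ gives $\Delta f_j$. So $f_j\to f$ and
$\Delta f_j\to\Delta f$ uniformly, with uniform Lipschitz bounds and uniform
Gaussian decay. Every bounded $f\in\mathrm{Dom}(\Delta)$ is a limit in the graph
norm of elements of $\D$ with values in $[\inf f\wedge0,\,\sup f\vee0]$.

{\bf ii)} \emph{Convergence of gradients.} Let $f\in\D$, put $w_j=\Gamma(f_j)$,
and let $L$ bound the Lipschitz constants of $f_j$ and $\Delta f_j$. For
$0\le\psi\in L^1\cap L^\infty$, \eqref{be} with $\varphi=P_s\psi$ and \eqref{L1}
give
$$\frac d{ds}\int w_j\,P_s\psi\,d\mm_j\ge-CL^2s^{-1/2}\|\psi\|_1.$$
Therefore
\begin{equation}\label{sub}
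w_j\le P_sw_j+CL^2\sqrt s\qquad(s\le t_0).
\end{equation}
The measures $w_j\mm_j$ are tight, by the Caccioppoli inequality
$$\int\zeta^2w_j\le2\int\zeta^2|f_j\Delta f_j|+4\int f_j^2\,\Gamma(\zeta).$$
Since mass is preserved,
$$\|w_j-P_sw_j\|_1=2\int(w_j-P_sw_j)_+\le2\int\min\{w_j,CL^2\sqrt s\}.$$
The right hand side tends to $0$ as $s\to0$, uniformly in $j$. For fixed $s$, the
functions $P_sw_j$ are equi-Lipschitz. Hence a subsequence of $w_j$ converges
strongly to some $w$, and $P_sw_j\to P_sw$ locally uniformly. Moreover,
$$\int w=-\lim_j\int f_j\Delta f_j\,d\mm_j=\E'(f).$$
By \eqref{sub}, $\lip f_j\le(P_sw_j+CL^2\sqrt s)^{1/2}$. Integrating along short
geodesics and passing to the limit gives
\begin{equation}\label{slope}
\lip f\le\big(P_sw+CL^2\sqrt s\big)^{1/2}\quad\text{everywhere on }X.
\end{equation}
Letting $s\to0$, we get $|\nabla f|^2\le w$ a.e. Thus $\E\le\E'$ on $\D$, and by
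density on $\mathrm{Dom}(\E')$.

{\bf iii)} \emph{Identification of the energy.} Let $h\in\Lip_{bs}(X)$. By
\cite{DGP} and a cut-off, $h$ extends to a function in $\Lip_{bs}(Z)$ with the
same asymptotic Lipschitz constant $\lip_ah$ at the points of $X$. Since
$\lip_ah$ is upper semicontinuous,
$$\frac1t\int h(h-P_th)\,d\mm=\lim_j\frac1t\int h(h-P_th)\,d\mm_j
\le\limsup_j\int(\lip_ah)^2d\mm_j\le\int(\lip_ah)^2d\mm.$$
The Cheeger energy is the relaxation of the last functional \cite{AGS}. Hence
$\E'\le\E$. So $\E=\E'$ is quadratic, $P_t$ is the heat flow of $X$, and
$w=\Gamma(f)$. By polarization,
\begin{equation}\label{strong}
\Gamma(f_j,g_j)\to\Gamma(f,g)\quad\text{strongly, for all }f,g\in\D.
\end{equation}
In particular, \eqref{be} passes to the limit for $f\in\D$ and
$0\le\varphi\in\D+\R$. (Add small constants to $\varphi_j$ to keep it
nonnegative.)

{\bf iv)} \emph{Regularity.} On $X_j$, apply \eqref{be} to $f\in\T$ and
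$\varphi=2M^2-f^2$, where $M=\|f\|_\infty$. With $a=\Delta f$ and $g=\Gamma(f)$,
we have $\Gamma_2(f;\varphi)=\int[\varphi a^2-3fag-g^2]$. Therefore
$$\int g^2\le\int\Big[2M^2a^2+3M|a|g+2|K_j|M^2g+2A_jMg^{3/2}\Big].$$
By Young's inequality, \eqref{reg} holds with a constant independent of $j$. By
\eqref{strong} it holds on $X$ for $f\in\D$, and by Fatou's lemma for $f\in\T$.
Remark \ref{rem} i) now extends \eqref{be} to all admissible $f$ and $\varphi$.

{\bf v)} \emph{The Sobolev-to-Lipschitz property.} Let $f\in W^{1,2}(X)$ with
$|\nabla f|\le1$. By truncation we may assume that $f$ is bounded. Put
$F=\int\chi(t)P_tf\,dt$, where $\chi$ is a smooth probability density supported
in $(0,\tau)$. Theorem \ref{grad} i) applies on $X$ and gives
$\Gamma(F)\le1+C\sqrt\tau$.

Approximate $f$ boundedly and in $L^2$ by functions in $\Lip_{bs}$. The
corresponding elements of $\D$ satisfy \eqref{slope} with a common constant $L$,
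and they converge to $F$ locally uniformly and in $W^{1,2}$. Hence
$(\Lip\,F)^2\le1+C\sqrt\tau+CL^2\sqrt s$. Let $s\to0$ and then $\tau\to0$.
\end{proof}

We keep the notation $\D$, also for a single space, regarded as a constant
sequence.

\section{Tangents and Rectifiability}

A \emph{tangent} at $x$ is a pmGH limit of $(X,\d/r_j,\mm/V(x,r_j),x)$ with
$r_j\to0$. We use three known facts.
\begin{itemize}
\item[(a)] On a complete, locally doubling space with a local Poincar\'e
inequality, Lipschitz functions are differentiable a.e.\ with respect to
countably many finite-dimensional Lipschitz charts, and $\lip f=|\nabla f|$ a.e.\
\cite{Ch}. We denote by $k(x)$ the dimension of the chart at $x$.
\item[(b)] A $k$-dimensional chart pushes $\mm$ forward to a measure which is
absolutely continuous with respect to Lebesgue measure \cite{DMR}.
\item[(c)] If an $\RCD(0,N)$ space carries harmonic functions $F^1,\dots,F^k$
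with $\Gamma(F^a,F^b)=\delta^{ab}$, then it splits as a metric measure product
$\R^k\times Y'$, and $F$ is the projection to $\R^k$ \cite{Gi},
\cite[Lemma 1.21]{ABS}.
\end{itemize}

\begin{thm}\label{rect}
Let $X$ satisfy $\BE(K,N,A)$.

{\bf i)} Every tangent at every point is an $\RCD(0,N)$ space.

{\bf ii)} For $\mm$-a.e.\ $x$, we have $k(x)\le N$, and the only tangent at $x$
is $\R^{k(x)}$ with a multiple of Lebesgue measure.

{\bf iii)} For each $\eps>0$ and each $k$, the set $\{k(\cdot)=k\}$ is, up to a
null set, a countable union of Borel sets which are $(1+\eps)$-bi-Lipschitz to
subsets of $\R^k$ and on which $\mm\ll\HH^k$.
\end{thm}

\begin{proof}
{\bf i)} follows from Theorem \ref{compact} and Remark \ref{rem}.

{\bf ii)} Since $\D$ is dense in $W^{1,2}$, the set $\{k(\cdot)=k\}$ is covered
a.e.\ by countably many Borel subsets $W$ on each of which some $f\in\D^k$ has an
invertible Gram matrix $\G=(\Gamma(f^a,f^b))$. By (a), $(W,f)$ is a chart. Let
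$x\in W$ be a density point of $W$ and a Lebesgue point of $\G$. Let $Y$ be a
tangent at $x$ along $r_j$. Put
$$F_j=r_j^{-1}\G(x)^{-1/2}(f-f(x)).$$
On the rescaled spaces, these maps are equi-Lipschitz and
$\|\Delta F_j\|_\infty\to0$. Their Gram matrices converge to the identity in the
mean on balls. Let $F$ be a subsequential limit on $Y$. Passing to the limit in
$P_tu-u=\int_0^tP_s\Delta u\,ds$, for $u=F_j^a$ and $u=F_j^aF_j^b$, gives
$$P_tF^a=F^a,\qquad P_t(F^aF^b)=F^aF^b+2t\,\delta^{ab}.$$
By (c), $Y=\R^k\times Y'$.

Suppose that $Y'$ is not a point. Then $k+1$ functions from the class $\D$ of $Y$
have linearly independent gradients on a set of positive measure. By
\eqref{strong}, the same holds for their approximations on the rescaled spaces,
on subsets of a fixed ball whose measures are bounded from below. These subsets
are disjoint from $W$ up to null sets. This is impossible at a density point. So
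$Y=\R^k$, the map $F$ is an isometry, and $k\le N$.

{\bf iii)} Since every such limit $F$ is an isometry,
$$\lim_{y\to x}\frac{|\G(x)^{-1/2}(f(y)-f(x))|}{\d(x,y)}=1
\qquad\text{for a.e.\ }x\in W.$$
Split $W$ into countably many pieces of small diameter on which $\G^{-1/2}$ is
close to a fixed invertible matrix $\sf B$, and on which this quotient is close
to $1$ below a fixed scale. On each piece, ${\sf B}f$ is
$(1+\eps)$-bi-Lipschitz. Absolute continuity follows from (b).
\end{proof}

\section{Limits of Riemannian Manifolds}

In this section, $M_j\in\M(n,K,A)$, and constants depend on $(n,K,A)$. By
Proposition \ref{mfd}, all previous results apply. If $K_j,A_j\to0$, then every
limit of manifolds in $\M(n,K_j,A_j)$ satisfies $\BE(0,N,0)$ for all $N>n$, and
so it is an $\RCD(0,n)$ space.

\subsection{Constancy of the Dimension}

\begin{thm}\label{constdim}
If $X$ is a pmGH limit of the $M_j$ with normalized volume measures, then
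$k(\cdot)$ is constant a.e.
\end{thm}

\begin{proof}
{\bf i)} Let $f$ be a smooth function on $M\in\M(n,K,A)$, and put
$\vartheta_t(x)=\log p_t(x,x)$ for $t\le t_0$. Fix $x$ and put
$$\alpha=p_s(x,\cdot),\qquad\beta=p_{t-s}(x,\cdot),\qquad
J(s)=\int\alpha\,\Gamma(f,\beta).$$
By symmetry of the kernel,
$$J(0)=\tfrac12\,p_t(x,x)\,\Gamma(f,\vartheta_t)(x),\qquad
J(t/2)=-\tfrac12\int p_{t/2}(x,\cdot)^2\,\Delta f.$$
Integration by parts gives
$$J'(s)=-2\int\Hess f(\nabla\alpha,\nabla\beta)
-\int\alpha\,\Gamma(\Delta f,\beta).$$
For $s\le t/2$, Theorem \ref{kernel} gives
$|\nabla\beta|\le Ct^{-1/2}p_t(x,x)$. Theorem \ref{fisher} gives
$\int|\Hess f||\nabla\alpha|\le Cs^{-1/2}\big(P_s|\Hess f|^2(x)\big)^{1/2}$.
Hence
$$|\Gamma(f,\vartheta_t)|\le\frac C{\sqrt t}\int_0^{t/2}
\big(P_s|\Hess f|^2\big)^{1/2}\frac{ds}{\sqrt s}
+C\big(\|\Delta f\|_\infty+\Lip\,\Delta f\big).$$
The first term has $L^2$-norm at most $C\|\Hess f\|_2$. By \eqref{hess} with
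$\varphi=1$, this is at most $C(\|\Delta f\|_2+\|\nabla f\|_2)$.

{\bf ii)} Let $f,\varphi\in\D$ on $X$. Apply i) to $f_j$, multiply by
$\varphi_j$, integrate by parts, and pass to the limit using \eqref{strong}. We
obtain
$$\sup_{t\le t_0}\Big|\int\vartheta_t\,
\big[\Gamma(\varphi,f)+\varphi\Delta f\big]\Big|<\infty.$$
There is no problem at infinity. Indeed, with $o$ the base point,
$|\vartheta_t|\le C(1+|\log t|+\d(o,\cdot))$, while elements of $\D$ have
Gaussian decay and, by the Caccioppoli inequality, so do the local $L^2$-norms of
their gradients.

By Theorem \ref{rect}, $V(x,2r)/V(x,r)\to2^{k(x)}$ as $r\to0$ for a.e.\ $x$. So
$\vartheta_t/|\log t|\to k/2$ a.e.\ by Theorem \ref{kernel}. Dominated
convergence gives $\int k\,[\Gamma(\varphi,f)+\varphi\Delta f]=0$.

Now let $\varphi\to1$ boundedly with $\Lip\,\varphi\to0$. Then
$\int k\,\Delta f=0$ for all $f\in\D$, that is, $P_tk=k$. Thus $k$ has a
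continuous version. Since $k$ is integer-valued and $X$ is connected, $k$ is
constant.
\end{proof}

\subsection{Volume Convergence}

From now on, volume measures are not normalized. For $M\in\M(n,K,A)$ let
$I_t(x)$ be the Fisher information of $p_t(x,\cdot)$, and let
$$\NN_t(x)=-\int p_t(x,\cdot)\log p_t(x,\cdot)\,d\vol-\frac n2\log(4\pi et)$$
be the Nash entropy. Then $\NN_{0+}=0$ and $\partial_t\NN_t=I_t-\frac n{2t}$.
Proposition \ref{mfd} and Theorem \ref{fisher}, with $\eps=\theta=\sqrt t$, give
$I_t\le\frac n{2t}(1+C\sqrt t)$. Together with Theorem \ref{kernel}, we obtain
for $t\le t_0$
\begin{equation}\label{nash}
\NN_t-C\sqrt t\ \text{ is non-increasing},\qquad
\Big|\NN_t(x)-\log\frac{V(x,\sqrt t)}{t^{n/2}}\Big|\le C.
\end{equation}
We define $\NN_t$ by the same formula on limit spaces. By the Gaussian bounds, it
is continuous under the convergence in Theorem \ref{compact}. It is invariant
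under the rescaling $(\d,\mm,t)\mapsto(\d/r,\mm/r^n,t/r^2)$.

\begin{lma}\label{euclid}
Let $M_j\in\M(n,K_j,A_j)$ with $K_j,A_j\to0$. If $(M_j,x_j)\to(\R^n,0)$ in the
pointed Gromov--Hausdorff sense, then the volume measures converge to Lebesgue
measure.
\end{lma}

\begin{proof}
{\bf i)} By Theorem \ref{compact} and the splitting theorem \cite{Gi}, there are
$c_j>0$ such that $\mm_j=c_j^{-1}\vol$ converges to Lebesgue measure. Hence
$\NN_1(y_j)-\log c_j\to0$ for any $y_j\in B_1(x_j)$. By \eqref{nash} and scaling,
$\limsup\NN_1(y_j)\le0$. It remains to find points $y_j\in B_1(x_j)$ with
$\liminf\NN_1(y_j)\ge0$.

{\bf ii)} Let $H\in C_c^\infty(\R^n,\R^n)$ be the identity near $0$. Put
$u=\int\chi(t)P_th\,dt$, where $h=R\,H(\cdot/R)$ and $\int\chi=1$. Then
$|\Hess u|\le C/R$, and $\nabla u$ tends to the identity locally uniformly as
$R\to\infty$.

Apply \eqref{hess} to the components of the approximations $u_j$, with the
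approximations of a positive $\varphi\in\D$ as test functions. By \eqref{strong},
$$\limsup_j\int\varphi_j|\Hess u_j|^2d\mm_j\le2\,\Gamma_2(u;\varphi)
\le CR^{-2}\int\varphi.$$
Letting $R\to\infty$ slowly, we obtain maps $u_j:M_j\to\R^n$ with
$\Lip\,u_j\le C$ and $\delta_j:=\|\Delta u_j\|_\infty\to0$, whose Gram matrices
$\G_j$ satisfy
\begin{equation}\label{split}
\int_{B_\rho(x_j)}\big(|\G_j-\mathrm{Id}|^2+|\nabla\G_j|^2\big)\,d\mm_j\to0
\qquad(\forall\rho>0).
\end{equation}

{\bf iii)} Put $D_j(t,y)^2=\int|\G_j(z)-\G_j(y)|^2p_t(y,z)\,d\vol(z)$. By
spectral calculus, every $F\in W^{1,2}$ satisfies
$$\iint|F(z)-F(y)|^2p_t(y,z)\,d\vol(z)\,d\mm_j(y)\le2t\int|\nabla F|^2d\mm_j.$$
We apply this to $F=\zeta\cdot(\G_j-\mathrm{Id})$, where $\zeta$ is a
$1$-Lipschitz cut-off function equal to $1$ on $B_{\rho+1}(x_j)$ and supported in
$B_{\rho+2}(x_j)$. With \eqref{split} and Lemma \ref{tail}, we get
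$$\int_{B_1(x_j)}D_j(t,\cdot)^2\,d\mm_j\le o(1)\,t+Ce^{-\rho^2/10t}
\qquad(t\le1).$$
Let $j\to\infty$ and then $\rho\to\infty$. It follows that there are points
$y_j\in B_1(x_j)$ with
$$\G_j(y_j)\to\mathrm{Id},\qquad\int_0^1D_j(t,y_j)\,\frac{dt}t\to0.$$

{\bf iv)} We drop the index $j$. Put
$$v=\G(y)^{-1/2}(u-u(y)),\qquad\xi=\sum_av^a\nabla v^a,\qquad
\nu_t=p_t(y,\cdot)\,\vol,$$
and
$$\bar D(t)=D(t,y)+\frac1t\int_0^tD(s,y)\,ds+\delta\sqrt t.$$
The Gram matrix $\tilde\G$ of $v$ satisfies
$|\tilde\G-\mathrm{Id}|\le C|\G-\G(y)|$. Also $|v|\le C\d(y,\cdot)$ and
$|\Delta v|\le C\delta$. We have
$\dive\,\xi=\tr\tilde\G+v\cdot\Delta v=\frac12\Delta|v|^2$ and
$|\xi|^2=\tilde\G(v,v)$. Since $\int\d(y,\cdot)^4d\nu_t\le Ct^2$, it follows that
$$\int\dive\,\xi\,d\nu_t\ge n-C\bar D(t),\qquad
\int|\xi|^2d\nu_t\le\int|v|^2d\nu_t+Ct\bar D(t)\le2nt+Ct\bar D(t).$$
Integration by parts and the Cauchy--Schwarz inequality give
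$(\int\dive\,\xi\,d\nu_t)^2\le I_t(y)\int|\xi|^2d\nu_t$. Therefore
$I_t(y)\ge\frac n{2t}(1-C\bar D(t))$, and
$$\NN_1(y)\ge-C\int_0^1\bar D(t)\,\frac{dt}t
\ge-C\int_0^1D(t,y)\,\frac{dt}t-C\delta.$$
By iii), the right hand side tends to $0$.
\end{proof}

\begin{thm}\label{noncoll}
Let $M_j\in\M(n,K,A)$, and let $(M_j,x_j)\to(X,o)$ in the pointed
Gromov--Hausdorff sense.

{\bf i)} If $\inf_j\vol(B_1(x_j))>0$, then the volume measures converge to
$\HH^n$. Every tangent at every point of $X$ is a metric cone, and it is an
$\RCD(0,n)$ space with the measure $\HH^n$.

{\bf ii)} If $X$ is a smooth closed Riemannian $n$-manifold, then
$\vol(M_j)\to\vol(X)$, and $M_j$ is diffeomorphic to $X$ for all large $j$.
\end{thm}

\begin{proof}
{\bf i)} By \eqref{nash} and \eqref{distort}, the ratios $V(x,r)/r^n$ for
$r\le r_0$ are bounded from above and from below, locally uniformly. So every
subsequential limit $\mm$ of the volume measures is locally comparable to
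$\HH^n$, and $k\equiv n$ in Theorem \ref{rect}.

Let $x$ be a point whose only tangent is $\R^n$. Lemma \ref{euclid}, applied to
diagonal sequences of rescaled manifolds, gives $V(x,r)/(\omega_nr^n)\to1$, where
$\omega_n$ is the volume of the unit ball. On a rectifiable space of locally
finite $\HH^n$-measure, $\HH^n$ also has density $1$ a.e.\ \cite{Ki}. Hence
$\mm=\HH^n$.

Now let $x\in X$ be arbitrary. By \eqref{nash}, $\NN_t(x)$ has a finite limit as
$t\to0$. A tangent $(Y,y)$ at $x$ is a noncollapsed limit of rescaled manifolds.
So it is an $\RCD(0,n)$ space with the measure $\HH^n$, and $t\mapsto\NN_t(y)$ is
constant.

The ratio $\Theta(r)=\HH^n(B_r(y))/(\omega_nr^n)$ is non-increasing by the
Bishop--Gromov inequality. If it is constant, then $Y$ is a metric measure cone
\cite{DG1}. In particular, the blow-ups and blow-downs of $Y$ at $y$ are cones,
with ratios $\Theta(0+)$ and $\Theta(\infty)$. On a cone with ratio $\Theta$, the
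heat kernel at the vertex is $\Theta^{-1}(4\pi t)^{-n/2}e^{-\d^2/4t}$, so that
$\NN_t=\log\Theta$. Consequently
\begin{equation}\label{ends}
\lim_{t\to0}\NN_t(y)=\log\Theta(0+),\qquad
\lim_{t\to\infty}\NN_t(y)=\log\Theta(\infty).
\end{equation}
Thus $\Theta$ is constant and $Y$ is a cone.

{\bf ii)} The volumes cannot tend to $0$ along a subsequence. Otherwise,
rescaling by slowly increasing factors would contradict Lemma \ref{euclid}. So i)
applies, and for fixed $t$ the entropies $\NN_t$ of $M_j$ converge uniformly to
that of $X$. The latter tends to $0$ uniformly as $t\to0$.

Let $z_j\in M_j$ and $s_j\to0$. By \eqref{nash}, $\NN_{s_j^2t}(z_j)\to0$ for
every $t>0$. Hence every limit of $(M_j,\d/s_j,z_j)$ is an $\RCD(0,n)$ space with
the measure $\HH^n$ and with $\NN_t\equiv0$ at the base point. By \eqref{ends},
it has $\Theta\equiv1$, and so it is $\R^n$ \cite{DG2}.

Thus for each $\eps>0$ there is $r>0$ with the following property: for all large
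$j$, every ball of radius $s\le r$ in $M_j$ is $\eps s$-close to a Euclidean ball
in the Gromov--Hausdorff distance. The same holds in $X$. By the intrinsic
Reifenberg theorem \cite[Appendix 1]{CC}, for $\eps\le\eps(n)$ two closed
Riemannian manifolds with this property are diffeomorphic once they are
sufficiently close to each other in terms of $r$.
\end{proof}

\subsection{Structures with Bounded Torsion}

We conclude with two classes of manifolds on which no pointwise bound for the
Riemannian Ricci tensor is assumed.

\begin{cor}\label{torsion}
Fix $n$ and $\Lambda$. Each of the following classes of closed connected
$n$-manifolds lies in some $\M(n,K,A)$, with $K,A$ depending only on $n$ and
$\Lambda$:
\begin{itemize}
\item[(a)] Hermitian manifolds with $|d\omega|\le\Lambda$ and first Chern--Ricci
form $\ge-\Lambda\omega$;
\item[(b)] manifolds with an $SU(m)$-, $Sp(m)$-, $G_2$- or
$\mathrm{Spin}(7)$-structure whose intrinsic torsion is bounded by $\Lambda$;
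\item[(c)] $G_2$-structures $\phi$ with $d\phi=0$ and scalar curvature
$\ge-\Lambda$.
\end{itemize}
In particular, these classes are precompact in the pointed Gromov--Hausdorff
topology, and Theorems \ref{rect}, \ref{constdim} and \ref{noncoll} apply to
their limits.
\end{cor}

\begin{proof}
Let $G$ be the structure group and $\mathfrak g$ its Lie algebra. In (a) and (b)
there is a $G$-connection $\nabla+D$ with $|D|\le C(n)\Lambda$, namely the Chern
connection or the minimal connection. Its curvature takes values in
$\mathfrak g$. So the $\mathfrak g^\perp$-component of the Riemann tensor is a
linear function of $\nabla D$ and $D\otimes D$.

In case (b), every algebraic curvature tensor with values in $\mathfrak g$ is
Ricci-flat. Hence $\Ric$ is a $G$-equivariant linear function of the
$\mathfrak g^\perp$-component.

In case (a), let $\rho$ be the $2$-form obtained by tracing the Riemann tensor
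with the complex structure $J$. The tensor $\Ric-\rho(\cdot,J\cdot)$ vanishes on
K\"ahler curvature tensors, so it is again an equivariant linear function of the
$\mathfrak g^\perp$-component. Moreover, $\rho$ differs from the Chern--Ricci
form by a linear function of $\nabla D$ and $D\otimes D$.

All coefficient tensors which occur here are parallel for $\nabla+D$. Their
$\nabla$-derivatives are therefore bounded, and Lemma \ref{criterion} applies.

Finally, if $d\phi=0$, then the scalar curvature is a negative constant multiple
of the squared norm of the intrinsic torsion \cite{Br}. So (c) reduces to (b).
\end{proof}

\begin{thebibliography}{BGHZ}\small
\bibitem[AGS]{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, Density of Lipschitz
functions and equivalence of weak gradients in metric measure spaces,
\emph{Rev. Mat. Iberoam.} 29 (2013).
\bibitem[AH]{AH} L.~Ambrosio, S.~Honda, New stability results for sequences of
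metric measure spaces with uniform Ricci bounds from below, in \emph{Measure
Theory in Non-Smooth Spaces}, De Gruyter, 2017.
\bibitem[AT]{AT} L.~Ambrosio, D.~Trevisan, Well-posedness of Lagrangian flows and
continuity equations in metric measure spaces, \emph{Anal. PDE} 7 (2014).
\bibitem[ABS]{ABS} G.~Antonelli, E.~Bru\`e, D.~Semola, Volume bounds for the
quantitative singular strata of non collapsed RCD metric measure spaces,
\emph{Anal. Geom. Metr. Spaces} 7 (2019).
\bibitem[BRRT]{BRRT} M.~Braun, C.~Rigoni, C.~Rose, D.~Tewodrose, Doubling,
Poincar\'e and Gromov--Hausdorff precompactness for tamed spaces,
arXiv:2610.11478.
\bibitem[BGHZ]{BGHZ} C.~Brena, N.~Gigli, S.~Honda, X.~Zhu, Weakly non-collapsed
RCD spaces are strongly non-collapsed, \emph{J. Reine Angew. Math.} 794 (2023).
\bibitem[BS]{BS} E.~Bru\`e, D.~Semola, Constancy of the dimension for
RCD$(K,N)$ spaces via regularity of Lagrangian flows, \emph{Comm. Pure Appl.
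Math.} 73 (2020).
\bibitem[Br]{Br} R.~Bryant, Some remarks on $G_2$-structures, \emph{Proceedings
of the G\"okova Geometry-Topology Conference 2005}.
\bibitem[CMT1]{CMT1} G.~Carron, I.~Mondello, D.~Tewodrose, Limits of manifolds
with a Kato bound on the Ricci curvature, \emph{Geom. Topol.} 28 (2024).
\bibitem[CMT2]{CMT2} G.~Carron, I.~Mondello, D.~Tewodrose, Kato meets
Bakry--\'Emery, preprint, 2023.
\bibitem[Ch]{Ch} J.~Cheeger, Differentiability of Lipschitz functions on metric
measure spaces, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem[CC]{CC} J.~Cheeger, T.~Colding, On the structure of spaces with Ricci
curvature bounded below I, \emph{J. Differential Geom.} 46 (1997).
\bibitem[Co]{Co} T.~Colding, Ricci curvature and volume convergence,
\emph{Ann. of Math.} 145 (1997).
\bibitem[CS]{CS} T.~Coulhon, A.~Sikora, Riesz meets Sobolev, \emph{Colloq. Math.}
118 (2010).
\bibitem[DG1]{DG1} G.~De Philippis, N.~Gigli, From volume cone to metric cone in
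the nonsmooth setting, \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem[DG2]{DG2} G.~De Philippis, N.~Gigli, Non-collapsed spaces with Ricci
curvature bounded from below, \emph{J. \'Ec. polytech. Math.} 5 (2018).
\bibitem[DMR]{DMR} G.~De Philippis, A.~Marchese, F.~Rindler, On a conjecture of
Cheeger, in \emph{Measure Theory in Non-Smooth Spaces}, De Gruyter, 2017.
\bibitem[DGP]{DGP} S.~Di Marino, N.~Gigli, A.~Pratelli, Global Lipschitz
extension preserving local constants, \emph{Rend. Lincei Mat. Appl.} 31 (2020).
\bibitem[EKS]{EKS} M.~Erbar, K.~Kuwada, K.-T.~Sturm, On the equivalence of the
entropic curvature-dimension condition and Bochner's inequality on metric measure
spaces, \emph{Invent. Math.} 201 (2015).
\bibitem[ERST]{ERST} M.~Erbar, C.~Rigoni, K.-T.~Sturm, L.~Tamanini, Tamed spaces
-- Dirichlet spaces with distribution-valued Ricci bounds, \emph{J. Math. Pures
Appl.} 161 (2022).
\bibitem[GST]{GST} U.~Gianazza, G.~Savar\'e, G.~Toscani, The Wasserstein gradient
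flow of the Fisher information and the quantum drift-diffusion equation,
\emph{Arch. Ration. Mech. Anal.} 194 (2009).
\bibitem[Gi]{Gi} N.~Gigli, The splitting theorem in non-smooth context,
arXiv:1302.5555.
\bibitem[GMS]{GMS} N.~Gigli, A.~Mondino, G.~Savar\'e, Convergence of pointed
non-compact metric measure spaces and stability of Ricci curvature bounds and
heat flows, \emph{Proc. Lond. Math. Soc.} 111 (2015).
\bibitem[Ha]{Ha} R.~Hamilton, A matrix Harnack estimate for the heat equation,
\emph{Comm. Anal. Geom.} 1 (1993).
\bibitem[HS]{HS} W.~Hebisch, L.~Saloff-Coste, On the relation between elliptic
and parabolic Harnack inequalities, \emph{Ann. Inst. Fourier} 51 (2001).
\bibitem[Ki]{Ki} B.~Kirchheim, Rectifiable metric spaces: local structure and
regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994).
\bibitem[MN]{MN} A.~Mondino, A.~Naber, Structure theory of metric measure spaces
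with lower Ricci curvature bounds, \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem[Na]{Na} J.~Nash, Continuity of solutions of parabolic and elliptic
equations, \emph{Amer. J. Math.} 80 (1958).
\bibitem[Ni]{Ni} L.~Ni, The entropy formula for linear heat equation,
\emph{J. Geom. Anal.} 14 (2004).
\bibitem[PW]{PW} P.~Petersen, G.~Wei, Relative volume comparison with integral
curvature bounds, \emph{Geom. Funct. Anal.} 7 (1997).
\bibitem[St]{St} K.-T.~Sturm, Distribution-valued Ricci bounds for metric measure
spaces, singular time changes, and gradient estimates for Neumann heat flows,
\emph{Geom. Funct. Anal.} 30 (2020), arXiv:1910.13712.
\bibitem[WZ]{WZ} F.~Wang, X.~Zhu, The structure of spaces with Bakry--\'Emery
Ricci curvature bounded below, \emph{J. Reine Angew. Math.} 757 (2019).
\bibitem[ZZ]{ZZ} Q.~S.~Zhang, M.~Zhu, Bounds on harmonic radius and limits of
manifolds with bounded Bakry--\'Emery Ricci curvature, \emph{J. Geom. Anal.} 29
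(2019).
\end{thebibliography}

\end{document}
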